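\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\title[Monodromy of singularities in positive characteristic]{The monodromy group of an isolated hypersurface singularity in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic $p>0$ the Milnor number of an isolated hypersurface singularity changes with the equation. The vanishing cycles of a versal deformation, and the monodromy group acting on them, do not. We determine the set of vanishing cycles, and with it the monodromy group, for every isolated hypersurface singularity of positive dimension over an algebraically closed field of characteristic $p$, for all primes $\ell\neq p$ at once. No tameness is assumed, and $p=2$ is allowed. In even dimension the group is finite exactly for the simple singularities. Apart from these and three parabolic families, it is as large as the intersection form permits. The main step is to show that the group does not grow when the deformation is extended to mixed characteristic.
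\medskip

\noindent Keywords: Singularities in positive characteristic, vanishing cycles, monodromy groups

\noindent Mathematics Subject Classification: 14B05, 14B07, 14D05, 14F20, 32S40
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and let $n\geqslant1$. An \emph{isolated hypersurface singularity} of dimension $n$ is a scheme $X=\operatorname{Spec}k[[x_0,\dots,x_n]]/(f)$ whose Tjurina algebra $k[[x]]/(f,\partial_0f,\dots,\partial_nf)$ is nonzero and finite dimensional. The \emph{Milnor number} $\mu(f)$ is the dimension of $k[[x]]/(\partial_0f,\dots,\partial_nf)$.

Over $\C$, this number is the rank of the middle homology of the Milnor fibre. That lattice carries an intersection form, a set of \emph{vanishing cycles}, and an action of the \emph{monodromy group} of a versal deformation, which is generated by the Picard--Lefschetz transformations in the vanishing cycles. The main facts about these objects are the following. Up to sign, the vanishing cycles form one orbit (Gabrielov \cite{G1}, Lazzeri \cite{La}). For even $n$, the group is finite if and only if $X$ is of type $A$, $D$ or $E$ (Arnold \cite{A}). The group and the vanishing cycles were determined by Ebeling \cite{E} for even $n$, and by Chmutov \cite{C} and Janssen \cite{J} for odd $n$.

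From now on $k$ has characteristic $p>0$. Then even the Milnor number is not an invariant of $X$.

\begin{example}[{\cite[Example 1.1]{HRS}}]\label{first}
For $f=y^p+x^{p+1}$ one has $\mu(f)=\infty$ and $\mu((1+y)f)=p^2$. The conductor of this branch is $p(p-1)$.
\end{example}

Deligne \cite[XVI]{SGA7} showed that a finite Milnor number is the sum of the rank $b$ of the $\ell$-adic vanishing cohomology and a Swan conductor, the number of \emph{wild vanishing cycles}. For a plane branch $b$ is the conductor, and Hefez, Rodrigues and Salom\~ao \cite{HRS} proved that $\mu(f)=b$ when the semigroup of values is tame. Related criteria appear in \cite{GBP,AC}. These results count vanishing cycles. Greuel and Nguyen \cite{GN} remarked that the wild ones are hard to understand geometrically.

This paper studies the structure that lies behind the number $b$. Put $\Lambda=\prod_{\ell\neq p}\Z_\ell$. A versal deformation of $X$ gives a free $\Lambda$-module $V$ of rank $b$, with an intersection form, a set of vanishing cycles and a monodromy group $\Gamma$. Our main result, Theorem \ref{main}, determines the vanishing cycles and $\Gamma$ for every $X$ and every $p$. In even dimension it says that, unless $X$ is simple or parabolic, the vanishing cycles are \emph{all} the vectors with
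\[
\ip vv=2\qquad\text{and}\qquad \ip vV=\Lambda .
\]
It also says that $\Gamma$ is finite exactly when $X$ is simple. For a plane branch, including the one in Example \ref{first}, it gives the full symplectic group over $\Z_\ell$ for every odd $\ell\ne p$. The theorem does not treat $p$-adic coefficients, and it does not compute the Swan conductor of a given equation.

The closest earlier results that we know are two. For rational double points of surfaces, Shepherd-Barron \cite{SB} obtained the Weyl group in all characteristics, building on Artin \cite{Ar}. For Lefschetz pencils, Deligne \cite[4.4]{D} proved that the $\ell$-adic monodromy is open in the symplectic group in odd dimension, and is either open in the orthogonal group or finite in even dimension. That alternative does not say which case occurs, and it does not give the integral group.

The complex proofs use a basis of vanishing cycles with connected Dynkin diagram. In characteristic $p$ a basis of vanishing cycles can have a totally disconnected diagram (Example \ref{last}). We use instead the lifts of $X$ to characteristic zero, without asking them to have Milnor number $b$. The difficulty is that monodromy groups can shrink under reduction modulo $p$. Theorem \ref{key} shows that this does not happen here. The remaining group theory adapts the arguments of Ebeling and Janssen to $\Lambda$-modules. The idea of starting them from one known singularity in the family is taken from \cite{E} and from Beauville \cite{B}.

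\section{Vanishing cycles and the Picard--Lefschetz formula}

Cohomology with coefficients in $\Lambda$ means the product of the $\ell$-adic cohomology groups for $\ell\neq p$. The $\ell$-component of a $\Lambda$-module $M$ is written $M_\ell$. We fix an isomorphism $\Lambda(1)\simeq\Lambda$ and omit Tate twists. A subscript in parentheses denotes strict henselization. A \emph{node} is a double point whose projectivized tangent cone is a smooth quadric.

Let $B$ be a strictly henselian noetherian local scheme over $\Z_{(p)}$. Let $\pi\colon\Y\to B$ be proper and flat, with fibres of dimension $n$ that have only isolated hypersurface singularities. Let $Y_0$ be the closed fibre and $U\subset B$ the open set over which $\pi$ is smooth. Viewing $R\Gamma(Y_0,\Lambda)$ as a constant complex on $B$, put
\[
\Phi=\Phi(\Y)=\operatorname{Cone}\bigl(R\Gamma(Y_0,\Lambda)\longrightarrow R\pi_*\Lambda\bigr).
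\]
Its stalk at the closed point is zero. We use two standard facts about its stalk at a geometric point $t$. Both hold with coefficients in $\F_\ell$ as well.

\begin{enumerate}
\item[(A)] By proper base change and the local acyclicity of smooth morphisms, $\Phi_t$ is the sum, over the singular points $y$ of $Y_0$, of the reduced cohomology complexes of $\Y_{(y)}\times_BB_{(t)}$. So $\Phi$ depends only on the germs $\Y_{(y)}\to B$.
\item[(B)] Pulling back to a trait that joins $t$ to the closed point identifies $\Phi_t$ with the usual complex of vanishing cycles. Hence $H^i(\Phi_t)=0$ for $i>n$. If $t$ lies in $U$, then $H^i(\Phi_t)=0$ for $i\neq n$ and $H^n(\Phi_t)$ is free (\cite[I, \S4]{SGA7}, \cite[\S2]{I}). Its rank is $(-1)^n(\chi(Y_t)-\chi(Y_0))$.
\end{enumerate}

For a geometric point $\eta$ of $U$, put $V=H^n(\Phi_\eta)^\vee$. The group $\pi_1(U,\eta)$ acts on $V$. The map $H^n(Y_\eta,\Lambda)\to H^n(\Phi_\eta)$ and Poincar\'e duality give a map $V\to H^n(Y_\eta,\Lambda)$. The \emph{intersection form} $\ip{\ }{\ }$ is the pullback of the cup product, multiplied by $(-1)^{n/2}$ if $n$ is even.

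\begin{lemma}\label{adj}
Lift $\eta$ to $B_{(t)}$, and let $V'$ be the module attached to the family over $B_{(t)}$. Then $V'$ maps isometrically onto a direct summand of $V$.
\end{lemma}

\begin{proof}
Let $\Phi'$ be the complex attached to the family over $B_{(t)}$. There is a distinguished triangle $\Phi_t\to\Phi_\eta\to\Phi'_\eta$, whose second map is compatible with the maps from $R\Gamma(Y_\eta,\Lambda)$. Since $H^{n+1}(\Phi_t)=0$, the map $H^n(\Phi_\eta)\to H^n(\Phi'_\eta)$ is a surjection of free modules.
\end{proof}

Suppose that the only singular point of $Y_t$ is a node. Then $V'$ has rank one, and we call it a \emph{vanishing line} at $t$. Let $\delta$ be a generator. For even $n$ we can and do choose it with $\ip\delta\delta=2$ \cite[XV]{SGA7}. We define a group $G_\delta$, which depends only on the line, by
\[
\begin{array}{lll}
G_\delta=\{1,s_\delta\},& s_\delta(v)=v-\ip v\delta\delta,& n\text{ even},\\[2pt]
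G_\delta=\{s_\delta^\lambda;\ \lambda\in\Lambda\},\quad& s_\delta^\lambda(v)=v+\lambda\ip v\delta\delta,\quad& n\text{ odd}.
\end{array}
\]

\begin{lemma}[Picard--Lefschetz]\label{PL}
Suppose moreover that $B_{(t)}$ is a trait and that $\Y$ is regular at the node. Then the absolute Galois group of the function field of $B_{(t)}$ has image $G_\delta$ in $\operatorname{Aut}(V)$.
\end{lemma}

\begin{proof}
Let $\sigma$ belong to this Galois group. On the generic stalk of any complex on the trait, $\sigma-1$ is the map to the vanishing cycles followed by the variation, and this factorization is functorial. The map $R\pi_*\Lambda\to\Phi$ is an isomorphism on vanishing cycles at $t$. So the formulas for the variation in \cite[XV, \S3]{SGA7} apply to $H^n(\Phi_\eta)$, and by transposition to $V$. They read as follows.

If $n$ is odd, the local equation of $\Y$ is $q=a$, with $q$ a nondegenerate quadratic form. By regularity $a$ is a uniformizer. Then $\sigma$ acts as $s_\delta^{\pm\lambda(\sigma)}$, where $\lambda$ is the tame character, which maps onto $\Lambda$.

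If $n$ is even, the local equation is $\sum u_iv_i+z^2+az+a'=0$, where $z^2+az+a'$ has a double root on the closed fibre. Then $\sigma$ acts as $s_\delta$ if it exchanges the two roots on the generic fibre, and trivially otherwise. The ring $\Oh_{B_{(t)}}[z]/(z^2+az+a')$ is local and regular, hence a domain. So some $\sigma$ does exchange the roots, also when $p=2$.
\end{proof}

We now return to $X$. Let $W$ be the ring of Witt vectors of $k$, and let $m$ be a large even integer. By finite determinacy and Bertini's theorem, there is a form $F_0$ of degree $m$ whose zero set $Y_0\subset\PP^{n+1}$ has $X$ as its only singularity. Let $\mathbb A^N_W$ be the space of all forms of degree $m$, and let $S$ be its henselization at the $k$-point $F_0$. Let $S_0\subset S$ be defined by $p=0$, and let $\Y=\{F=0\}\to S$ be the universal hypersurface. Since $m$ is large, its germs over $S$ and over $S_0$ are versal deformations of $X$ over $W$ and over $k$. Both total spaces are regular.

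The pairs consisting of a form and a singular point of its zero set make up a vector bundle over $\PP^{n+1}_W$. Hence the non-smooth locus of $\Y\to S$ is regular. It is finite over $S$ and has one closed point, so it is irreducible. The same holds over $S_0$. Thus the discriminants $\Delta\subset S$ and $\Delta_0=\Delta\cap S_0\subset S_0$ are irreducible divisors. Over the generic point of either one, the geometric fibre has a single singular point, which is a node \cite[XVII]{SGA7}.

From now on $\eta$ is a geometric generic point of $S_0$, and $V$ is the corresponding module. The \emph{monodromy group} $\Gamma$ is the image of $\pi_1(S_0\setminus\Delta_0,\eta)$ in $\operatorname{Aut}(V)$. The \emph{vanishing lines of $X$} are the vanishing lines at the generic point of $\Delta_0$, for all liftings of $\eta$. A \emph{vanishing cycle} is a generator $\delta$ of such a line, with $\ip\delta\delta=2$ if $n$ is even.

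Versal deformations are unique up to smooth factors. So, by (A), we may compute $V$, $\Gamma$ and the vanishing lines from any proper family whose closed fibre has $X$ as its only singularity and whose germ there is versal.

\begin{proposition}\label{basic}
The group $\Gamma$ is topologically generated by the groups $G_\delta$, and it permutes the vanishing lines transitively. For every $\ell\neq p$, the $\ell$-components of the vanishing cycles span $V_\ell$. In particular, the radical $V_0$ of the form equals $V^\Gamma$.
\end{proposition}

\begin{proof}
The scheme $S_0$ is regular and simply connected. By purity of the branch locus, $\pi_1(S_0\setminus\Delta_0)$ is generated by the inertia groups at the generic point $\xi$ of $\Delta_0$, and Lemma \ref{PL} applies to them. The liftings of $\eta$ to $S_{0,(\xi)}$ are conjugate under the Galois group of $\eta$, which gives transitivity.

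Let $h\in\operatorname{Hom}(V,\F_\ell)$ vanish on all vanishing cycles. We must show that $h=0$. Take coefficients in $\F_\ell$ and put $K=\Phi[n]$ on $S_0$. Our complexes come from an \'etale neighbourhood of $F_0$, so we may use perverse sheaves.

The complement of $\Y$ in $\PP^{n+1}\times S_0$ is affine over $S_0$. By Artin's vanishing theorem \cite[\S4.1]{BBD}, the perverse cohomology sheaves of $R\pi_*\F_\ell[n+N]$ in negative degrees are constant. The same then holds for $K[N]$. By (B) these sheaves vanish generically, so they are zero. It follows that $K$ has no cohomology in negative degrees, and that $H^i_Z(S_0,K)=0$ for $i\leqslant1$ whenever $Z$ is closed of codimension at least two.

The functional $h$ is $\Gamma$-invariant, so it is a section of $\mathcal H^0(K)$ over $S_0\setminus\Delta_0$. The triangle in Lemma \ref{adj} identifies $\mathcal H^0(K)_\xi$ with the annihilator of a vanishing line. Hence $h$ extends over $\xi$, and therefore to an element of $H^0(S_0,K)$. This group is the stalk at the closed point, which is zero.
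\end{proof}

\begin{lemma}\label{susp}
\begin{enumerate}
\item[(a)] Replacing $f$ by $f+uv$, with new variables $u,v$, does not change the module $V$ or the group $\Gamma$.
\item[(b)] Let $p\neq2$, and let $V^+$ be the module of the suspension $X^+=\{f+z^2=0\}$. There is an isomorphism $V/2V\simeq V^+/2V^+$ under which the classes of vanishing cycles correspond.
\end{enumerate}
\end{lemma}

\begin{proof}
The families $F+uv$ and, for $p\neq2$, $F+z^2$ are versal, and their discriminant is $\Delta_0$. Constant sheaves on $\PP^{n+1}\times S_0$ contribute nothing to $\Phi$.

(a) Let $\rho\colon\mathcal Z\to\PP^{n+1}\times S_0$ be the conic bundle $uv+Fw^2=0$. Then $R^0\rho_*\Lambda=\Lambda$ and $R^1\rho_*\Lambda=0$. The trace map $R^2\rho_*\Lambda\to\Lambda$ is onto, with kernel the constant sheaf on $\Y$. Hence $\Phi(\mathcal Z)\simeq\Phi(\Y)[-2]$.

(b) Let $\rho\colon\mathcal Z\to\PP^{n+1}\times S_0$ be the double cover $z^2+F=0$, and let $j$ be the inclusion of the complement of $\Y$. The exact sequences
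\[
0\to\F_2\to\rho_*\F_2\to j_!\F_2\to0,\qquad 0\to j_!\F_2\to\F_2\to\F_{2,\Y}\to0
\]
give $\Phi(\mathcal Z)\simeq\Phi(\Y)[-1]$ with coefficients in $\F_2$. This is an isomorphism of complexes on $S_0$, so it respects the vanishing lines.
\end{proof}

\section{The monodromy group}

Let $n$ be even. We call $X$ \emph{simple} if it has an equation $g(x,y,z)+\sum u_iv_i$ in which $g$ defines a rational double point. By Greuel and Kr\"oning \cite{GK}, this is equivalent to being contact simple, and also to having finite Cohen--Macaulay type.

We call $X$ \emph{parabolic} if it has such an equation in which $g$ is weighted homogeneous of degree $d$, where the weights of $x,y,z$ and the degree are
\begin{equation}\label{weights}
(1,1,1;\,3),\qquad(1,1,2;\,4)\qquad\text{or}\qquad(2,1,3;\,6).
\end{equation}
These are the types $\widetilde E_6$, $\widetilde E_7$ and $\widetilde E_8$.

Since $\Gamma$ is generated by the groups $G_\delta$, it is known as soon as the vanishing cycles are. For a node of odd dimension, $V$ has rank one and $\Gamma$ is trivial. The following theorem covers all other singularities.

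\begin{theorem}[Main Theorem]\label{main}
Let $X$ be an isolated hypersurface singularity of dimension $n\geqslant1$ over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item[(i)] Let $n$ be even and $X$ simple or parabolic. Let $L$ be the Milnor lattice of a complex singularity of the same type. There is an isometry $V\simeq L\otimes\Lambda$ under which $\Gamma$ is the closure of the complex monodromy group. The vanishing lines are the lines spanned by limits of complex vanishing cycles.
\item[(ii)] Let $n$ be even and $X$ neither simple nor parabolic. Then $v\in V$ is a vanishing cycle if and only if $\ip vv=2$ and $\ip vV=\Lambda$.
\item[(iii)] Let $n$ be odd and $X$ not a node. Then $v\in V$ is a vanishing cycle if and only if $\ip vV=\Lambda$ and, when $p\neq2$, the class of $v$ modulo $2$ is the class of a vanishing cycle of $X^+$.
\end{enumerate}
In cases {\rm(ii)} and {\rm(iii)}, $\Gamma$ is transitive on the vanishing cycles. Moreover, for every $\ell\neq p$, its image $\Gamma_\ell$ is open in the group of isometries of $V_\ell$ that are the identity on the radical.
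\end{theorem}

The vanishing cycles of $X^+$ that appear in (iii) are given by (i) or (ii). Complex parabolic singularities have infinite monodromy, so we obtain Arnold's characterization in every characteristic.

\begin{corollary}
Let $n$ be even. Then $X$ is simple if and only if $\Gamma$ is finite, if and only if $\Gamma_\ell$ is finite for one $\ell\ne p$. In that case $\Gamma$ is the Weyl group of the type of $X$.
\end{corollary}

\begin{corollary}
Let $X$ be a singular plane branch with conductor $c$, and with any semigroup of values. Then $V$ is unimodular of rank $c$, and $\Gamma_\ell=\operatorname{Sp}_c(\Z_\ell)$ for every odd $\ell\ne p$.
\end{corollary}

\begin{proof}
The curve $Y_0$ is irreducible and universally homeomorphic to its normalization. So $H^1(Y_0,\Lambda)$ is a unimodular submodule of $H^1(Y_\eta,\Lambda)$. Its corank is twice the delta invariant, which is $c$, and $V$ is its orthogonal complement. By (iii), $\Gamma_\ell$ contains the transvections in all primitive vectors. These generate the symplectic group.
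\end{proof}

The Main Theorem rests on the next result, which is proved in Section \ref{keysection}.

\begin{theorem}[Key Theorem]\label{key}
Let $B\subset S$ be a regular closed subscheme not contained in $\Delta$. Suppose that, over each generic point of $B\cap\Delta$, the geometric fibre has a single singular point, that this point is a node, and that $\Y\times_SB$ is regular there. Then $\pi_1(B\setminus\Delta)$ and $\pi_1(S\setminus\Delta)$ have the same image in $\operatorname{Aut}(V)$. In particular, taking $B=S_0$, the image of $\pi_1(S\setminus\Delta)$ is $\Gamma$.
\end{theorem}

A \emph{lift} of $X$ is the singularity at the origin, over an algebraic closure of $W[1/p]$, of a series in $(x)^2W[[x]]$ that reduces to an equation of $X$. It is isolated, so it is defined over a countable field, and we regard it as a complex singularity.

\begin{corollary}\label{lift}
Let $L$ be the Milnor lattice of a lift $X'$ of $X$. There is an isometry of $L\otimes\Lambda$ onto a direct summand of $V$ that takes every vanishing cycle of $X'$ to a vanishing cycle of $X$.
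\end{corollary}

\begin{proof}
Transport the vanishing lines at the generic point of $\Delta$ to $V$ along paths in $S\setminus\Delta$. They form one orbit under $\pi_1(S\setminus\Delta)$, hence under $\Gamma$ by Theorem \ref{key}. By Lemma \ref{adj}, one of them is a direct summand of a vanishing line of $X$, and so is equal to it. Thus all of them are vanishing lines of $X$.

By versality, $X'$ occurs in the fibre over the geometric generic point $t$ of a $W$-point of $S$. Versality is an open condition, so the family over $S_{(t)}$ is versal for $X'$. By (A) and the comparison theorem, the summand that $X'$ contributes to the module of this family is $L\otimes\Lambda$. The complex vanishing cycles span vanishing lines at points lying over the generic point of $\Delta$. Now apply Lemma \ref{adj}.
\end{proof}

We need one fact about a parabolic polynomial $g$. It defines the cone over an elliptic curve $E$ with an ample line bundle $\mathcal L$. The Tjurina algebra embeds in the first cohomology of the tangent sheaf of the punctured cone (cf.\ \cite{P}). Its part of degree $d+j$ lands in $H^1(E,\mathcal A\otimes\mathcal L^j)$, where $\mathcal A$ is an extension of $\Oh_E$ by $\Oh_E$. This group is zero for $j>0$. Therefore:
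\begin{enumerate}
\item[(C)] Adding terms of degree $>d$ to $g$ does not change the singularity, and the polynomials of degree $\leqslant d$ give a versal deformation.
\end{enumerate}

We say that a complex singularity is \emph{adjacent} to those that occur in its versal deformation. Their Milnor lattices embed in its own, and vanishing cycles go to vanishing cycles \cite{AGV}. As usual, $T_{a,b,c}$ is the type of $x^a+y^b+z^c+xyz$ and of its suspensions.

\begin{lemma}\label{goodlift}
In case {\rm(i)} of Theorem \ref{main}, $X$ has a lift of the same type. In case {\rm(ii)}, it has a lift adjacent to $T_{3,3,4}$, $T_{2,4,5}$ or $T_{2,3,7}$. In case {\rm(iii)}, it has a lift adjacent to $A_2$.
\end{lemma}

\begin{proof}
Whenever we lift an equation, we lift its zero coefficients to zero.

(i) In the parabolic case, lift $g$. For a rational double point, the minimal resolution lifts to $W$ together with its exceptional curves, because the obstructions lie in the second cohomology of a coherent sheaf on it. This deformation blows down \cite{Ar} to a lift of the same type.

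(iii) The quadratic part of $f$ is degenerate, so in suitable coordinates it omits a variable. The lift is then not a node, and hence is adjacent to $A_2$.

(ii) A hyperbolic plane in the quadratic part can be split off from $f$ in any characteristic. So we may write $f=g+\sum u_iv_i$, where either $g$ has three variables, or $g$ has at least five variables and its quadratic part is the square of a linear form, possibly zero. In the second case the lift has corank at least four. It is then neither simple nor parabolic, so it is adjacent to one of the three types by Arnold's classification \cite{A,AGV}.

Let $g$ have three variables. We claim that, in suitable coordinates, all its terms have degree $\geqslant d$ for one of the systems \eqref{weights}. If $g$ has order at least three, the first system works. Otherwise its quadratic part is $z^2$, because it is not of type $A$. We follow Lipman's analysis of double points \cite[\S24]{Li}. Since $g$ is not of type $D$, the cubic part of $g(x,y,0)$ is zero or may be taken to be $x^3$. If it is zero, the second system works. If it is $x^3$, consider the terms $z^2+azy^2+a'y^4$ of $g$. They form a square, because $g$ is not of type $E_6$, so a change of $z$ makes $a=a'=0$. The monomials $xy^3$ and $y^5$ are then absent, because $g$ is not of type $E_7$ or $E_8$. So the third system works.

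Let $g_0$ be the part of degree $d$. It contains $z^2$ in the second case, and $z^2$ and $x^3$ in the third. By (C), its singularity is not isolated. A singular point other than the origin has $(x,y)\neq0$ in the second case and $y\neq0$ in the third. In all three cases, a weighted homogeneous change of coordinates moves this point to the $y$-axis. Then $g_0\in(x,z)^2$.

The lift of $g$ again has all its terms of degree $\geqslant d$, and its part of degree $d$ lies in $(x,z)^2$. The general complex series with these two properties has a nodal curve as its initial part and contains $y^{d+1}$. It is of type $T_{3,3,4}$, $T_{2,4,5}$ or $T_{2,3,7}$, respectively \cite{AGV}.
\end{proof}

\begin{lemma}\label{span}
Let $P\subset V$ be a unimodular submodule that contains a vanishing cycle, and let $\ell\neq p$. Let $\mathcal D$ be the set of vanishing cycles whose orthogonal projection to $P$ is nonzero modulo $\ell$. Then the $\ell$-components of the elements of $\mathcal D$ span $V_\ell$.
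\end{lemma}

\begin{proof}
Let $M\subset V_\ell$ be their span, and let $\delta$ be a vanishing cycle. If $\delta\in\mathcal D$, then $G_\delta$ preserves $M$, because $\delta_\ell\in M$. If $\delta\notin\mathcal D$, then $G_\delta$ does not change projections to $P$ modulo $\ell$, so it permutes $\mathcal D$. Thus $M$ is stable under $\Gamma$. As $\mathcal D$ is not empty, Proposition \ref{basic} gives $M=V_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Case (i).} Here $L=Q\oplus L_0$, where $Q$ is a root lattice and $L_0$ is the radical. The complex vanishing cycles are the vectors $\alpha+v$, with $\alpha$ a root of $Q$ and $v\in L_0$. For the type $\widetilde E_r$, the lattice $Q$ is $E_r$ and $L_0$ has rank two \cite{G2,AGV}. Let $\mathcal W$ be the Weyl group of $Q$.

We claim that $V$ has the same rank as $L$, and that $\Gamma$ acts on $V/V^\Gamma$ through a group of order at most $|\mathcal W|$. By Lemma \ref{susp}(a) we may assume that $n=2$.

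If $X$ is a rational double point, the family has a simultaneous minimal resolution after a finite surjective base change \cite{Ar}. This identifies $\Phi_\eta$ with the reduced cohomology of the exceptional curve, and $V$ with $Q\otimes\Lambda$, where $Q$ is spanned by the components of that curve. A vanishing line is spanned by the class of the $(-2)$-curve over a node. Specializing this curve to the closed fibre shows that its class is a root of $Q$. Hence $\Gamma\subset\mathcal W$.

If $X$ is of type $\widetilde E_r$, homogenize the versal family in (C) with a new variable of weight one. The closed fibre is a projective cone over $E$, of Euler characteristic $1$. The generic fibre is a del Pezzo surface of degree $9-r$, of Euler characteristic $r+3$. So $V$ has rank $r+2$. The Galois group acts on the second cohomology of this surface through $\mathcal W$, and $V/V_0$ is a subquotient of that cohomology. This proves the claim.

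We return to arbitrary even $n$. Lemma \ref{goodlift}, Corollary \ref{lift} and the claim give $V=L\otimes\Lambda$. They also show that $\Gamma$ contains the complex monodromy group and induces exactly $\mathcal W$ on $V/V_0$. For a vanishing cycle $\delta$, the element of $\mathcal W$ induced by $s_\delta$ is a reflection, hence the reflection in a root $\alpha$. So $\delta$ is a unit multiple of a vector of $\alpha+L_0\otimes\Lambda$. This proves (i).

\medskip
\textbf{Case (ii).} The form is even by Proposition \ref{basic}, so we may put $q(v)=\ip vv/2$. For an isotropic vector $e$ and for $w\perp e$, consider the Eichler transformation
\[
E(e,w)\colon v\longmapsto v+\ip ve w-\ip vw e-q(w)\ip ve e .
\]
It is additive in $w$, and $\gamma E(e,w)\gamma^{-1}=E(\gamma e,\gamma w)$ for every isometry $\gamma$.

By Gabrielov \cite{G2}, each of $T_{3,3,4}$, $T_{2,4,5}$, $T_{2,3,7}$ has a system of vanishing cycles whose diagram is the affine diagram of $E_r$, for $r=6,7,8$, with one more vertex $\beta$ joined to the affine vertex. By Lemma \ref{goodlift} and Corollary \ref{lift}, $X$ has such a system too.

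Let $Q$ be the root lattice $E_r$ inside this system. Let $e$ be the primitive isotropic vector of the affine lattice with $\ip e\beta=1$, and put $e'=\beta-e$. Then $H=\Lambda e\oplus\Lambda e'$ is a hyperbolic plane orthogonal to $Q$. For a root $\alpha$ of $Q$, the map $E(e,\alpha)=s_\alpha s_{\alpha+e}$ lies in the affine Weyl group, and hence in $\Gamma$. Also $s_\beta(e)=-e'$. Since $\Gamma$ is closed, it contains $E(e,w)$ and $E(e',w)$ for all $w\in Q\otimes\Lambda$.

For every $\ell$, the space $Q/\ell Q$ has a nondegenerate subspace of dimension at least three: use $A_4\subset Q$ for $\ell\neq5$, and $A_3\subset Q$ for $\ell=5$. By Hensel's lemma, $Q\otimes\Lambda$ contains a hyperbolic plane $H_1=\Lambda e_1\oplus\Lambda e_1'$. Identify $P=H\oplus H_1$ with the module of $2\times2$ matrices by
\[
ae+a'e'+ce_1+c'e_1'\longmapsto\begin{pmatrix}a&c\\-c'&a'\end{pmatrix}.
\]
For $w$ a multiple of $e_1$ or $e_1'$, the maps $E(e,w)$ and $E(e',w)$ are the elementary row and column operations, and they fix $P^\perp$. So $\Gamma$ contains the action of $\operatorname{SL}_2(\Lambda)\times\operatorname{SL}_2(\Lambda)$ on $P$. By Smith's normal form, this group moves any vector of $P$ into $H_1$. It also moves a vector that is nonzero modulo every $\ell$ to one with $a'=1$.

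Let $M=\{w\in H^\perp;\ E(e,w)\in\Gamma\}$. This is a closed subgroup of $H^\perp$, hence a $\Lambda$-submodule, and it contains $H_1$. We show that $M=H^\perp$. Fix $\ell$, and let $\delta=u+w$ be a vanishing cycle with $w\in P^\perp$ and with $u\in P$ nonzero modulo $\ell$. Without changing $w$, we may assume that $u\in H_1$. Then $s_\delta$ fixes $H$, so it preserves $M$. Hence $\ip y\delta\delta\in M$ for all $y\in H_1$. Choose $y$ so that $\ip y\delta$ is the idempotent of the factor $\Z_\ell$ of $\Lambda$. We get $\delta_\ell\in M$, and so $w_\ell\in M$. By Lemma \ref{span}, the vectors $w_\ell$ span $P^\perp_\ell$. This holds for every $\ell$, so $M=H^\perp$.

Now let $\ip vv=2$ and $\ip vV=\Lambda$. If the projection of $v$ to $P$ vanishes modulo $\ell$, choose $w_\ell\in P^\perp_\ell$ such that $\ip{v_\ell}{w_\ell}$ is a unit. For the other primes put $w_\ell=0$. After we apply $E(e,w)$, the projection of $v$ to $P$ is nonzero modulo every $\ell$. We may therefore assume that $v=ae+e'+w'$, with $w'\in H^\perp$. Then $E(e,-w')v$ has the form $a''e+e'$, and $a''=q(v)=1$. So $v\in\Gamma\beta$. Conversely, every vanishing cycle is a unit multiple of an element of $\Gamma\beta$, and so satisfies $\ip vV=\Lambda$.

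\medskip
\textbf{Case (iii).} Each $G_\delta$ is the product of its $\ell$-components. Hence $\Gamma=\prod\Gamma_\ell$, the set of vanishing cycles is also a product, and we may work in a single $V_\ell$.

By Lemma \ref{goodlift} and Corollary \ref{lift}, there are vanishing cycles $e,e'$ with $\ip e{e'}=1$. Let $P$ be their span. Their transvections generate $\operatorname{SL}(P)$, which is transitive on the primitive vectors of $P$. For $w\in P^\perp$ put
\[
E_w(v)=v+\ip ve w+\ip vw e .
\]
Since $E_wE_{w'}\in E_{w+w'}G_e$, the set $M=\{w\in P^\perp;\ E_w\in\Gamma_\ell\}$ is a closed subgroup, hence a submodule.

Let $u+w$ be a vanishing cycle, with $u\in P$ primitive and $w\in P^\perp$. Then $e+w$ and $-e+w$ are vanishing cycles, and
\[
s_{e+w}^{1}\,s_{-e+w}^{-1}=E_{2w}.
\]
By Lemma \ref{span}, $M$ contains $2P^\perp$. Since $E_w(e'+w)=e'$, the orbit $\Gamma_\ell e'$ contains every vector $u+w$ with $u\in P$ primitive and $w\in2P^\perp$.

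Let $\ell$ be odd and $\ip v{V_\ell}=\Z_\ell$. If the projection of $v$ to $P$ is not primitive, choose $w\in P^\perp$ with $\ip vw$ a unit. The projection of $E_wv$ is then primitive. In either case $v\in\Gamma_\ell e'$.

Let $\ell=2$, and let $v$ be congruent modulo $2$ to a vanishing cycle. After applying an element of $\Gamma_2$, we have $v\equiv e'$ modulo $2$. So again $v\in\Gamma_2e'$.

Conversely, every vanishing cycle is a unit multiple of a conjugate of $e'$, and so satisfies $\ip vV=\Lambda$. Together with Lemma \ref{susp}(b), this proves (iii).

\medskip
\textbf{Openness.} The isometries of $V_\ell$ that are the identity on the radical form an $\ell$-adic Lie group. Its Lie algebra is spanned over $\Q_\ell$ by the operators
\[
A(y,y')\colon v\longmapsto\ip vy y'-(-1)^n\ip v{y'}y .
\]
In both cases, the Lie algebra of $\Gamma_\ell$ contains $A(e,w)$ and $A(e',w)$ for all $w$ orthogonal to $e$ and $e'$. For odd $n$ it also contains $\mathfrak{sl}(P)$. The bracket of $A(e,w)$ and $A(e',w')$ is $\pm A(w,w')\pm\ip w{w'}A(e,e')$. For even $n$, taking $w=w'$ non-isotropic gives $A(e,e')$. Hence all the operators $A(y,y')$ lie in the Lie algebra of $\Gamma_\ell$, and $\Gamma_\ell$ is open.
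\end{proof}

\section{Proof of the Key Theorem}\label{keysection}

The divisor $\Delta$ is far from having normal crossings, and for $p=2$ the monodromy along $\Delta_0$ can be wild. So the usual specialization theorem for tame fundamental groups does not apply. We first compare the two groups near a nodal fibre.

\begin{lemma}\label{local}
Let $\xi$ be a geometric generic point of $B\cap\Delta$. Then $\pi_1(B_{(\xi)}\setminus\Delta)$ and $\pi_1(S_{(\xi)}\setminus\Delta)$ have the same image in $\operatorname{Aut}(V)$.
\end{lemma}

\begin{proof}
Take the base point in $B_{(\xi)}\setminus\Delta$, and let $\Lambda\delta$ be the vanishing line at $\xi$. The scheme $B_{(\xi)}$ is a trait, so the first image is $G_\delta$, by Lemma \ref{PL}.

By purity, the second group is generated by the inertia groups at the generic points of the discriminant in $S_{(\xi)}$. These points lie over the generic point of $\Delta$. By Lemma \ref{PL}, each inertia group has image $G_{\delta'}$ for some vanishing line $\Lambda\delta'$. Lemma \ref{adj}, applied to the family over $S_{(\xi)}$, shows that $\Lambda\delta'$ is a direct summand of $\Lambda\delta$. So the two lines are equal, and $G_{\delta'}=G_\delta$.
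\end{proof}

The passage from these points to the whole of $B$ uses the following result \cite[XIII, 2.1]{SGA2}.

\medskip
\noindent\textbf{Grothendieck's Connectedness Theorem.}
\emph{Let $R$ be a complete noetherian local domain and let $a_1,\dots,a_c$ lie in its maximal ideal. Then $\operatorname{Spec}R/(a_1,\dots,a_c)$ cannot be disconnected by removing a closed subset of dimension less than $\dim R-c-1$.}
\medskip

The conclusion holds for an excellent normal local domain too, since its completion is a domain.

\begin{proof}[Proof of Theorem \ref{key}]
Let $G$ be a finite continuous quotient of the image of $\pi_1(S\setminus\Delta)$ in $\operatorname{Aut}(V)$. It defines a connected Galois \'etale cover of $S\setminus\Delta$. Let $S'$ be the normalization of $S$ in this cover, and let $B'\subset S'$ be the inverse image of $B$. It suffices to prove that $B'$ is irreducible. Indeed, the cover then stays connected over $B\setminus\Delta$, so that $\pi_1(B\setminus\Delta)$ maps onto $G$.

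Since $S$ is henselian and excellent, $S'$ is the spectrum of an excellent normal local domain. The regular subscheme $B$ is defined by $c=\dim S-\dim B$ equations. So every irreducible component of $B'$ has dimension at least $\dim B$. As $B'$ is finite over $B$, every component dominates $B$.

Suppose that $B'$ is reducible. By the Connectedness Theorem, two of its components contain a common point $\xi'$ whose closure has dimension $\dim B-1$. Over $B\setminus\Delta$ the scheme $B'$ is \'etale, hence regular. Therefore the image $\xi$ of $\xi'$ is a generic point of $B\cap\Delta$. The two components give two distinct points of $S'_{(\xi')}$ over the generic point of $B_{(\xi)}$.

On the other hand, $S'_{(\xi')}$ restricts to a connected Galois cover of $S_{(\xi)}\setminus\Delta$, whose group is the image of $\pi_1(S_{(\xi)}\setminus\Delta)$ in $G$. By Lemma \ref{local}, $\pi_1(B_{(\xi)}\setminus\Delta)$ maps onto this group. So exactly one point of $S'_{(\xi')}$ lies over the generic point of $B_{(\xi)}$. This is a contradiction.
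\end{proof}

We close with an example showing that a basis of vanishing cycles need not determine $\Gamma$, even when it comes from a single nodal fibre.

\begin{example}\label{last}
Let $p=2$ and $f=z^2+x^3+y^5$, a rational double point of type $E_8$. For $t\neq0$, the singular points of the surface $f+txy=0$ lie over the solutions of $x^2=ty$, $y^4=tx$. There are eight of them, and all are nodes. By Lemma \ref{adj}, their vanishing cycles are mutually orthogonal and span a direct summand of $V$. Since $V$ has rank eight, they form a basis. Over $\C$ no singularity splits in this way \cite{G1,La}. The eight reflections generate a group of order $2^8$, whereas $\Gamma$ is the whole Weyl group of $E_8$.
\end{example}

\end{document}
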